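\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{fullpage}

\newcommand\R{{\mathbb{R}}}
\newcommand\C{{\mathbb{C}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\E{{\mathbf{E}}}
\newcommand\eps{{\varepsilon}}
\newcommand\diag{\operatorname{diag}}
\newcommand\tr{\operatorname{trace}}

\theoremstyle{plain}
  \newtheorem{theorem}{Theorem}[section]
  \newtheorem{proposition}[theorem]{Proposition}
  \newtheorem{lemma}[theorem]{Lemma}
  \newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
  \newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
  \newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Spectral radius for an arbitrary variance profile]{Outliers and the spectral radius of random matrices with an arbitrary variance profile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectral radius of a centred random matrix $X$ with independent entries is close to $\rho(S)^{1/2}$ when its matrix of variances $S$ is flat, but for other $S$ there can be outliers far beyond this radius. We determine the spectral radius up to absolute constants for every $S$ when the entries are Gaussian. Its square behaves like the Perron eigenvalue of $\diag(\xi) S$, where $\xi$ is a vector of independent exponential variables, and both are described by a deterministic variational formula. For all subgaussian entries we prove an upper bound with sharp leading constant. In particular, if $S$ has bounded row sums and entries smaller than every negative power of $\log n$, then there are no outliers beyond $\rho(S)^{1/2}$; no fixed power of $\log n$ suffices for this.
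\end{abstract}

\maketitle

\section{Introduction}

We study how far from the origin the eigenvalues of a non-Hermitian random matrix with independent entries can lie, when nothing is assumed about the variances. Write $\rho(A)$ for the spectral radius of a matrix $A$.

\begin{definition}[Variance profile]
Let $S = (s_{ij})$ be an $n \times n$ matrix with non-negative entries. A \emph{random matrix with profile $S$} is a matrix $X = (\sqrt{s_{ij}}\, x_{ij})$, where the $x_{ij}$ are independent complex random variables with $\E x_{ij} = 0$ and $\E |x_{ij}|^2 = 1$. We call $X$ \emph{real} (resp.\ \emph{complex}) \emph{Gaussian} if the $x_{ij}$ have distribution $N(0,1)_\R$ (resp.\ $N(0,1)_\C$). For $K \geq 1$, we call $X$ \emph{$K$-subgaussian} if $\E |x_{ij}|^k \leq (Kk)^{k/2}$ for all $k \geq 1$. Gaussian matrices are $1$-subgaussian.
\end{definition}

For identically distributed entries the answer is known, by work of Geman \cite{geman} and Bai and Yin \cite{baiyin}, and in the following form by Bordenave, Chafa\"i and Garc\'ia-Zelada \cite{bcg}.

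\begin{theorem}[The iid case]\label{iid}
If $s_{ij} = 1/n$ and the $x_{ij}$ are copies of a fixed random variable, then $\rho(X)$ converges to $1$ in probability.
\end{theorem}

Thus the circular law has no outliers. A result of this type is the starting point of Tao's analysis \cite{tao} of the outliers created by a bounded rank perturbation. It is also the basis for the stability criteria of May \cite{may} in ecology and of Rajan and Abbott \cite{rajan} for neural networks. In these applications the variances encode the architecture of a network, and one would like to know what replaces Theorem \ref{iid} for a general $S$.

The standard prediction is $\rho(X)^2 \approx \rho(S)$. Alt, Erd\H{o}s and Kr\"uger \cite{aek} proved this, with a nearly optimal rate, when all the $s_{ij}$ are comparable to $1/n$ and the entries obey moment and regularity conditions. Upper bounds for sparser profiles are due to Benaych-Georges, Bordenave and Knowles \cite{bbk}, Hachem and Louvaris \cite{hl}, and Han \cite{han}. These require the variances to be small, and impose further conditions on $S$ or replace $\rho(S)$ by the largest row or column sum. Han and Song \cite{hs} recently established the circular law for doubly stochastic profiles with small entries, which gives a lower bound in that case.

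For the operator norm the corresponding problem has been solved. Bandeira and van Handel \cite{bvh} found an upper bound with sharp leading constant, and Lata{\l}a, van Handel and Youssef \cite{lvy} showed that for every Gaussian profile the expected norm is comparable to the expected largest Euclidean norm of a row or column. This does not determine $\rho(X)$, which vanishes for a strictly triangular profile and is invariant under diagonal conjugation. As far as we know, no two-sided estimate for $\rho(X)$ valid for all $S$ has been available. Our main result is such an estimate.

\begin{definition}[Boosted Perron eigenvalues]
For $a \in [0,\infty)^n$ put $\rho_S(a) := \rho(\diag(a) S)$. For $q \geq 1$ let
$$ \mathcal{D}_q := \{ d \in [0,\infty)^n : d_1 + \ldots + d_k \leq q + \log k \hbox{ for all } 1 \leq k \leq n \},$$
and define
$$ \Lambda_q(S) := \min_{\text{orderings}}\ \max_{d \in \mathcal{D}_q} \rho_S(1+d).$$
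The minimum is over simultaneous permutations of the rows and columns of $S$, and $1+d$ is the vector $(1+d_i)_{i \leq n}$. Throughout, $\xi = (\xi_1,\ldots,\xi_n)$ is a vector of independent exponential random variables of mean one.
\end{definition}

\begin{theorem}[Spectral radius for an arbitrary profile]\label{main}
Let $X$ be a real or complex Gaussian matrix with profile $S$. Then for every $q \geq 1$,
\begin{equation}\label{equiv}
\left(\E \rho(X)^{2q}\right)^{1/q} \asymp \left(\E \rho_S(\xi)^q\right)^{1/q} \asymp \Lambda_q(S).
\end{equation}
Moreover $\P( \rho(X)^2 < \delta \Lambda_1(S) ) \ll \delta^{1/2}$ for all $\delta > 0$. The implied constants are absolute; in particular they do not depend on $n$, $S$ or $q$.
\end{theorem}

So both the typical size and the upper tail of $\rho(X)^2$ are those of the Perron eigenvalue of a non-negative matrix containing only $n$ random variables. The reason for the exponential distribution is simple. If $X$ is complex Gaussian and $u$ is a fixed vector, then the vector $|Xu|^2$ of squared moduli has the law of $\diag(\xi) S |u|^2$. Discarding the phases in the equation $Xu = \lambda u$ therefore leads to the Perron equation for $\diag(\xi)S$. Of course an eigenvector is not a fixed vector, and the phases cannot be discarded for free.

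\begin{remark}\label{examples}
Here are three examples. If $S$ is diagonal with decreasing entries, then $\rho_S(\xi) = \max_k s_{kk} \xi_k$, which is of size $\max_k s_{kk}(1+\log k)$. If $s_{ij} = 1$, then $\rho_S(\xi) = \xi_1+\ldots+\xi_n$; compare Kostlan's theorem \cite{kostlan} that the squared moduli of the eigenvalues are independent Gamma variables with parameters $1,\ldots,n$. Finally, let $S$ consist of $N$ disjoint stars with $N$ leaves each, with variance $N^{-1/2}$ on both orientations of each edge. Then $\rho(S) = 1$ and the variances are $O(n^{-1/4})$, yet Theorem \ref{main} shows that $\rho(X)$ has size $(\log n)^{1/4}$. In this example the matrix $(|X_{ij}|^2)$ has spectral radius $1+o(1)$ with high probability. Thus the natural analogue of the theorem of \cite{lvy}, that $\rho(X)^2$ is comparable to $\rho((|X_{ij}|^2))$, is false.
\end{remark}

The upper bound does not need Gaussian entries, and holds with a sharp leading constant.

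\begin{theorem}[Sharp upper bound]\label{upper}
Let $X$ be a $K$-subgaussian matrix with profile $S$, and let $0 < \eps \leq 1$. There is $C \geq 1$, depending only on $K$ and $\eps$, such that for every $q \geq 1$ one has
$$ \rho(X)^2 \leq (1+\eps) \max_{d \in \mathcal{D}_q} \rho_S(1+Cd)$$
with probability at least $1 - e^{-q}$. The same statement holds with $\rho_S(\xi)$ in place of $\rho(X)^2$.
\end{theorem}

We prove this in Section \ref{upper-sec}. It says that the prediction $\rho(S)$ can be exceeded only if the Perron eigenvalue is sensitive to boosting some rows by a total amount $O(\log n)$. The next corollary, proved in Section \ref{small-sec}, identifies how small the variances must be to rule this out.

\begin{corollary}[No outliers for small variances]\label{small}
Fix $K$. For each $n$ let $X_n$ be a $K$-subgaussian matrix whose profile $S_n$ has row sums at most $1$ and entries at most $\delta_n$.
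\begin{enumerate}
\item[(i)] If $\delta_n \log n \to 0$, then almost surely $\rho(X_n) \leq 1+o(1)$.
\item[(ii)] If $\delta_n \log^A n \to 0$ for every $A$, then almost surely $\rho(X_n)^2 \leq \rho(S_n) + o(1)$.
\item[(iii)] For every $A > 1$ there are complex Gaussian examples with $\delta_n \leq \log^{-A} n$, and with column sums also at most $1$, such that $\rho(S_n) \to e^{-A}$ but $\rho(X_n)^2 \geq e^{1-A} - o(1)$ with probability $1-o(1)$.
\end{enumerate}
\end{corollary}

Part (i) is close to the bound in \cite{han}. Parts (ii) and (iii) show that the condition needed for the bound $\rho(S_n)$ is strictly stronger than the familiar condition in (i).

\begin{remark}
If the entries of $X$ are independent and symmetric, we may condition on their moduli. Theorem \ref{upper} and \eqref{equiv} then give $\E \rho(X)^2 \ll \E \rho( (\xi_i |X_{ij}|^2) )$, with no assumption on the tails. The lower bound in \eqref{equiv} does not extend to all subgaussian entries, as a diagonal matrix of random signs shows.
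\end{remark}

\begin{remark}
Our lower bounds lose a constant factor. We expect that for complex Gaussian matrices $\rho(X)^2/\rho_S(\xi) \to 1$ in probability whenever $\log \rho_S(\xi)$ is concentrated, but we do not prove this.
\end{remark}

The upper bound is a moment computation. Instead of walks of a fixed length we use walks stopped according to the label of the current vertex, and this removes the dependence on $n$. Repeated visits reinforce the walk, and we control them by a diagonal conjugation that is updated at every step. The lower bound has three parts. In Section \ref{perron-sec} we show that $\rho(S) \ll \E \rho(X)^2$. In Section \ref{plant-sec} we show that an eigenvalue of size $\rho_S(1+d)^{1/2}$ can be planted by shifting the $v$-th row of the Gaussian variables by a vector of length at most $\sqrt{d_v}$. In Section \ref{order-sec} we order the rows so that such shifts have little effect when $d \in \mathcal{D}_q$, and deduce Theorem \ref{main}.

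Several of the ingredients are borrowed. Logarithmic weights on reordered vertices come from the work on norms in \cite{lvy}. The replacement argument in Section \ref{plant-sec} is modelled on McDiarmid's coupling \cite{mcd} in percolation. The ordering in Section \ref{order-sec} is by the stable influences familiar from the analysis of Boolean functions \cite{od}. The passage from complex to real entries is a form of the holomorphic rotation used in \cite{ckmyz}.

\subsection{Notation and standard facts}

We write $A \ll B$ if $A \leq CB$ for an absolute constant $C$, and $A \asymp B$ if $A \ll B \ll A$. A \emph{walk} of length $|\gamma| = p$ is a sequence $\gamma = (\gamma_0,\ldots,\gamma_p)$ of vertices in $\{1,\ldots,n\}$. For a matrix $A$ we put $A_\gamma := \prod_{i=1}^p A_{\gamma_{i-1} \gamma_i}$. We let $d_w(\gamma)$ be the number of $0 \leq i < p$ with $\gamma_i = w$, that is, the number of departures from $w$. We will use three facts.

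\begin{enumerate}
\item[(F1)] The function $\rho_S(a)$ is non-decreasing and homogeneous of degree one in $a$. By Kingman's theorem \cite{kingman}, $\log \rho_S(a)$ is a convex function of $(\log a_1,\ldots,\log a_n)$. Hence, if $a$ is random, the $\log a_i$ are integrable, and $\theta > 0$, then $\E \rho_S(a)^\theta \geq \rho_S( \exp \E \log a )^\theta$.
\item[(F2)] If $A(\zeta)$ is a holomorphic matrix-valued function and $\theta>0$, then $\rho(A(\zeta))^\theta$ is subharmonic \cite{ves}. Averaging over $M + e^{i\alpha} Z$ shows that $\E \rho(M+Z)^\theta \geq \rho(M)^\theta$ for deterministic $M$ and complex Gaussian $Z$ with any profile. In particular, $\E \rho(Z)^\theta$ is non-decreasing in the profile.
\item[(F3)] If $g$ has distribution $N(0,1)_\C$, then $|g|^2$ is exponential with mean one, and $\E \log |g|^2 \geq -\log 2$. Also $\E \log |g+b|^2 \geq \log |b|^2$ for $b \in \C$.
\end{enumerate}

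If $\rho(S) = 0$, then $S$ has no cycles and all the quantities in Theorems \ref{main} and \ref{upper} vanish. In proving these theorems we therefore assume that $\rho(S) > 0$.

\section{The upper bound}\label{upper-sec}

This section proves Theorem \ref{upper}. Let $\eta := \eps/12$, and let $\kappa \geq 1$ be a constant depending only on $K$ and $\eps$, which is fixed in the proof of Lemma \ref{moment}. Define
$$ \ell_k := \left\lceil \eta^{-1} \left( q + \log \frac{2}{\eta^2} + 2 \log k \right) \right\rceil, \qquad \omega_k := e^{-\eta \ell_k},$$
so that
\begin{equation}\label{omega}
\sum_k \omega_k \leq \eta^2 e^{-q}.
\end{equation}
Let $\mathcal{E}$ be the set of vectors $d$ of non-negative integers with $d_1+\ldots+d_k \leq 2\ell_k$ for all $k$. Choose $C = C(K,\eps) \geq 1$ so large that $\kappa d + \kappa \eta^{-1} e_v \in C \mathcal{D}_q$ for all $d \in \mathcal{E}$ and all basis vectors $e_v$. Put
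$$ \Lambda := \max_{d \in \mathcal{D}_q} \rho_S(1+Cd), \qquad t_0 := \frac{1}{(1+\eta)\Lambda}, \qquad t := \frac{t_0}{(1+\eta)^3}, \qquad h := (I - t_0 S)^{-1} \mathbf{1},$$
where $\mathbf{1} = (1,\ldots,1)$. The entries of $h$ are positive.

\subsection{Reinforced walks}

Set $\varphi(d) := \prod_{i=0}^{d-1} (1+\kappa i)$, so that $\varphi(d) \geq d!$, and set $\Phi(\gamma) := \prod_w \varphi(d_w(\gamma))$. In $\Phi(\gamma)$, a departure from a vertex which has been left $i$ times before receives the factor $1+\kappa i$.

\begin{lemma}[Reinforced walk bound]\label{reinforce}
For every vertex $u$ and every $p \geq 0$,
$$ \sum_{\gamma:\ \gamma_0 = u,\ |\gamma| = p,\ d(\gamma) \in \mathcal{E}} t_0^p S_\gamma \Phi(\gamma) h(\gamma_p) \leq (1+\eta)^p h(u).$$
\end{lemma}

\begin{proof}
For $d \in \mathcal{E}$ let $h_d := (I - t_0 \diag(1+\kappa d) S)^{-1} \mathbf{1}$. The Neumann series converges, and shows that $h_d \geq h_0 = h$. We claim that
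\begin{equation}\label{step}
(1+\kappa d_v)\, t_0 (S h_{d+e_v})(v) \leq (1+\eta) h_d(v) \qquad \hbox{whenever } d+e_v \in \mathcal{E}.
\end{equation}
Note that $\mathcal{E}$ is closed under decreasing coordinates. Summing over the last step and inducting on $p$, we see that \eqref{step} implies the lemma with $h(\gamma_p)$ replaced by the larger quantity $h_{d(\gamma)}(\gamma_p)$.

To prove \eqref{step}, let $a := 1+\kappa d$, and let $a^x$ be $a$ with its $v$-th coordinate changed to $x$. Put
$$H(x) := t_0 \left( S (I - t_0 \diag(a^x) S)^{-1} \mathbf{1} \right)(v).$$
This is a sum over walks of positive length from $v$. Splitting at the second departure from $v$, if there is one, gives $H(x) = H(0) + F x H(x)$. Here $F$ is the total weight of first-return walks at $v$, with no factor $x$ on the initial step. By the choice of $C$ we have $t_0 \rho_S(a^x) < 1$ for $x = a_v + \kappa + \kappa/\eta$, and so $(a_v + \kappa + \kappa/\eta) F < 1$. Therefore
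$$ H(a_v+\kappa) = \left( 1 + \frac{\kappa F}{1 - (a_v+\kappa) F} \right) H(a_v) \leq (1+\eta) H(a_v).$$
The left side of \eqref{step} is $a_v H(a_v+\kappa)$, while $h_d(v) = 1 + a_v H(a_v)$. This proves \eqref{step}.
\end{proof}

\subsection{Stopped walks}

Call a walk $\gamma$ \emph{incomplete} if $i < \ell_{\gamma_i}$ for all $1 \leq i \leq |\gamma|$; this includes the walks of length zero. Call it \emph{complete} if it is obtained from an incomplete walk by adding one step, but is not itself incomplete. A complete walk of length $p$ satisfies
\begin{equation}\label{complete}
p \geq \ell_{\gamma_p} \qquad \hbox{and} \qquad d_1(\gamma) + \ldots + d_k(\gamma) \leq \ell_k \quad \hbox{for all } k,
\end{equation}
since $\ell$ is non-decreasing and hence the vertices $1,\ldots,k$ can only be left at times $0 \leq i < \ell_k$.

Let $Y_p(u,v)$ be the sum of $X_\gamma$ over complete walks of length $p$ from $u$ to $v$, and let $Y(z) := \sum_{p \geq 1} z^p Y_p$. Define $Z(z)$ in the same way from the incomplete walks. Both are matrix polynomials in $z$. A one-step extension of an incomplete walk is either complete or incomplete, so $z Z(z) X = Z(z) - I + Y(z)$, that is,
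$$ I - Y(z) = Z(z) (I - zX).$$
Consequently,
\begin{equation}\label{criterion}
\hbox{if $\lambda \neq 0$ is an eigenvalue of $X$, then $1$ is an eigenvalue of $Y(1/\lambda)$.}
\end{equation}

\begin{lemma}[Second moment]\label{moment}
For a suitable $\kappa = \kappa(K,\eps)$ and all $u,v$,
\begin{equation}\label{mom}
\sum_{p \geq 1} t^p \E |Y_p(u,v)|^2 \leq \sum_{\gamma: u \to v,\ |\gamma| \geq 1,\ d(\gamma) \in \mathcal{E}} ((1+\eta)t)^{|\gamma|} S_\gamma \Phi(\gamma).
\end{equation}
\end{lemma}

\begin{proof}
Expand the left side as a sum over pairs of complete walks from $u$ to $v$ of equal length. For a directed edge $e$, let $N_e$ be the number of times it is used by the two walks together. Let $\nu_w$ be the sum of $N_e$ over the edges leaving $w$. Only pairs in which no $N_e$ equals $1$ contribute, and $\nu \in \mathcal{E}$ by \eqref{complete}.

Given $N$, the pair is determined by listing at each vertex the successive edges along which the first walk, and then the second, leaves that vertex. So the left side of \eqref{mom} is at most
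\begin{equation}\label{Nsum}
\sum_N \prod_e (t s_e)^{N_e/2} \prod_{w: \nu_w > 0} A_w, \qquad A_w := \nu_w! \prod_{e \text{ from } w} \frac{\E |x_e|^{N_e}}{N_e!},
\end{equation}
where $N$ ranges over the multiplicities of contributing pairs.

Now $N/2$ is a flow of value one from $u$ to $v$ (a circulation if $u=v$). By the integrality theorem for flows with integer lower and upper capacities \cite[Chapter 11]{schrijver}, we can round it up or down on every edge to an integer flow $m$ of the same kind. By first splitting each vertex into an edge, we can ensure that the out-degree $d_w$ of $m$ at each $w$ is also a rounding of $\nu_w/2$. The flow $m' := N - m$, with out-degrees $d'_w$, has the same properties, and $d, d' \in \mathcal{E}$.

As no $N_e$ equals $1$, both $m$ and $m'$ have the same support as $N$, which is connected and contains $u$. They are therefore edge multiplicities of walks from $u$ to $v$. By the BEST theorem \cite[\S 5.6]{stanley}, the number of walks from $u$ to $v$ with multiplicities $m$ is at least
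\begin{equation}\label{best}
\prod_{w: d_w > 0} B_w(m), \qquad B_w(m) := \frac{(d_w-1)!}{\prod_{e \text{ from } w} m_e!}.
\end{equation}
(Fix the last exits of one such walk, and order the other exits at each vertex arbitrarily.)

We compare $A_w$ with $B_w$. We have $\E |x_e|^k / k! \leq (e^2 K)^{k/2} k^{-k/2}$ and $m_e!\, m'_e! \leq N_e^{N_e}$. Also $\nu_w! \leq 2^{\nu_w} d_w!\, d'_w!$ and $d! \leq 2^d (d-1)!$. With $C_1 := 8e^2K$, these give
\begin{equation}\label{AB}
A_w^2 \leq C_1^{d_w} d_w!\, B_w(m) \cdot C_1^{d'_w} d'_w!\, B_w(m').
\end{equation}
Let $C_2 := C_1^2/\eta$. Define $\beta(1,2) := 1$, $\beta(1,3) := \eta$, and $\beta(d,\nu) := C_2^d d!$ for $d \geq 2$. Then
$$ A_w^2 \leq \beta(d_w,\nu_w) B_w(m) \cdot \beta(d'_w,\nu_w) B_w(m').$$
Indeed, if $\nu_w = 2$ then $A_w = B_w(m) = B_w(m') = 1$. If $\nu_w = 3$ then $\{d_w,d'_w\} = \{1,2\}$, and if $\nu_w \geq 4$ then $d_w, d'_w \geq 2$; in both cases we apply \eqref{AB}.

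By the arithmetic-geometric mean inequality, \eqref{Nsum} is thus at most
$$ \sum_m \prod_e (t s_e)^{m_e} \prod_{w: d_w > 0} B_w(m) \sum_N \prod_{w: d_w>0} \beta(d_w,\nu_w).$$
Here $m$ ranges over the multiplicities of walks of positive length from $u$ to $v$ with $d \in \mathcal{E}$. The inner sum is over $N$ with the same support as $m$, and with $N_e \geq 2$ and $|N_e - 2m_e| \leq 1$ on this support. It factors over the vertices. A vertex with $d_w = 1$ contributes $1+\eta$. A vertex with $d_w = d \geq 2$ contributes at most $(3C_2)^d d!$. If we take $\kappa := (6C_2)^2$, this is at most $\kappa^{d-1} (d-1)! \leq \varphi(d)$. The claim now follows from \eqref{best}.
\end{proof}

Combining the two lemmas, we obtain for every $u$
\begin{equation}\label{rowsum}
\sum_{p \geq 1} \sum_v t^p \E |Y_p(u,v)|^2 h(v) \leq \sum_{p \geq 1} (1+\eta)^{-p} h(u) = \frac{h(u)}{\eta}.
\end{equation}
Let $D := \diag( (\omega_u/h(u))^{1/2} )$, and put
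$$ W := \sum_{p \geq 1} (te^{-\eta})^p \| D Y_p D^{-1} \|_F^2,$$
where $\|\cdot\|_F$ is the Frobenius norm. By \eqref{complete}, $Y_p(u,v)$ vanishes unless $e^{-\eta p} \leq \omega_v$. Hence \eqref{rowsum} and \eqref{omega} give $\E W \leq \eta^{-1} \sum_u \omega_u \leq \eta e^{-q}$. So $W < \eta$ with probability at least $1-e^{-q}$. On this event, Cauchy--Schwarz gives
$$ \| D Y(z) D^{-1} \|_F^2 \leq W \sum_{p \geq 1} e^{-\eta p} < 1 \qquad \hbox{for all } |z|^2 \leq t e^{-2\eta}.$$
From \eqref{criterion} we conclude that $\rho(X)^2 \leq e^{2\eta}/t \leq e^{6\eta} \Lambda \leq (1+\eps) \Lambda$.

For the last assertion of the theorem, form $Y_p$ from $\diag(\xi) S$ instead of $X$. Its entries are now non-negative. Since $\E \xi_w^d = d! \leq \varphi(d)$, the bounds \eqref{mom} and \eqref{rowsum} hold with $\E Y_p(u,v)$ in place of $\E |Y_p(u,v)|^2$. The sum of all the entries of $D^2 Y(te^{-\eta}) D^{-2}$ therefore has expectation at most $e^{-q}$. When this sum is less than $1$, we have $\rho(Y(z)) < 1$ for all $|z| \leq te^{-\eta}$, and then \eqref{criterion} gives $\rho_S(\xi) \leq e^\eta/t \leq (1+\eps)\Lambda$. This proves Theorem \ref{upper}.

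\section{Small variances}\label{small-sec}

We next deduce Corollary \ref{small}. Fix $\eps$ and apply Theorem \ref{upper} with $q = 2\log n$. By the Borel--Cantelli lemma, almost surely for all large $n$,
$$ \rho(X_n)^2 \leq (1+\eps) \max \{ \rho_{S_n}(1+d) : d \geq 0,\ d_1+\ldots+d_n \leq b \}, \qquad b := 3C \log n.$$
The matrix $S_n \diag(1+d)$ has spectral radius $\rho_{S_n}(1+d)$ and row sums at most $1+\delta_n b$. This gives (i).

For (ii), fix an integer $N \geq 2$, and let $(1+d)^N$ denote the coordinatewise power. Since $\sum_v ((1+d_v)^N - 1) \leq (1+b)^N$, the same row sum bound gives
$$\rho_{S_n}((1+d)^N) \leq 1 + \delta_n (1+b)^N = 1+o(1).$$
By (F1), and because $\rho(S_n) \leq 1$,
$$ \rho_{S_n}(1+d) \leq \rho(S_n)^{1-1/N} \rho_{S_n}((1+d)^N)^{1/N} \leq \rho(S_n) + \frac{1}{N} + o(1).$$
Now let $N \to \infty$ and $\eps \to 0$.

For (iii), put $w := \lceil \log^A n \rceil$ and $\ell := \lceil \log\log n \rceil$. A \emph{ring} consists of layers $V_0,\ldots,V_{\ell-1}$, where $V_0$ is a single vertex and every other layer has $w$ vertices. Each edge from $V_i$ to $V_{i+1}$ (indices modulo $\ell$) has variance $1/w$. Let $S_n$ consist of $\lfloor n/(\ell w) \rfloor$ disjoint rings, padded with zeroes. All row and column sums are at most $1$, and $\rho(S_n) = w^{-1/\ell} \to e^{-A}$.

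In a given ring, the non-zero eigenvalues $\lambda$ of $X_n$ are the $\ell$-th roots of the product of the $\ell$ blocks, which is a scalar. Multiplying the blocks one at a time shows that $|\lambda|^{2\ell}$ has the law of
$$w^{-1} \xi_0 \prod_{i=1}^{\ell-1} \frac{\Gamma_i}{w}.$$
Here $\xi_0$ is exponential, each $\Gamma_i$ is a sum of $w$ exponentials, and all these are independent. The product over $i$ has mean $1$ and variance $o(1)$, and there are $n^{1-o(1)}$ independent rings. So with probability $1-o(1)$, in some ring the product is at least $1/2$ and $\xi_0 \geq \frac{1}{2} \log n$. Then $\rho(X_n)^2 \geq (\frac{\log n}{4w})^{1/\ell}$, which tends to $e^{1-A}$.

\section{The Perron eigenvalue of the profile}\label{perron-sec}

We now turn to lower bounds. In this section and the next, $X$ is complex Gaussian with profile $S$.

\begin{proposition}\label{base}
One has $\rho(S) \leq 96\, \E \rho(X)^2$.
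\end{proposition}

Write $r^2 := \E \rho(X)^2$, and fix a vertex $v$. For a set $B \ni v$ and $p \geq 1$, let $f_p^B(j)$ be the sum of $X_\gamma$ over walks of length $p$ from $j$ to $v$ with $\gamma_1,\ldots,\gamma_{p-1} \notin B$. Let $c_p^B(j)$ be the sum of $S_\gamma$ over those of these walks for which $\gamma_1,\ldots,\gamma_{p-1}$ are also distinct.

\begin{lemma}\label{saw}
If $j \in B$, then $\exp \E \log |f_p^B(j)|^2 \geq 2^{-p} c_p^B(j)$.
\end{lemma}

\begin{proof}
We induct on $p$. The case $p=1$ is (F3). For $p \geq 2$ we have
$$f_p^B(j) = \sum_{l \notin B} X_{jl} f_{p-1}^B(l).$$
As $j \in B$, the coefficients $f_{p-1}^B(l)$ do not involve row $j$. Integrate over this row using (F3), and then apply Jensen's inequality to the convex function $x \mapsto \log \sum_l s_{jl} e^{x_l}$. This gives
$$ \exp \E \log |f_p^B(j)|^2 \geq \frac{1}{2} \sum_{l \notin B} s_{jl} \exp \E \log |f_{p-1}^B(l)|^2.$$
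If row $l$ is multiplied by $\zeta$, then $f_{p-1}^B(l)$ becomes a polynomial in $\zeta$ of the form $\zeta f_{p-1}^{B \cup \{l\}}(l) + O(\zeta^2)$. The law of $X$ is unchanged when $|\zeta|=1$, so Jensen's formula gives
$$\E \log |f_{p-1}^B(l)|^2 \geq \E \log |f_{p-1}^{B \cup \{l\}}(l)|^2.$$
Now apply the induction hypothesis and the identity $c_p^B(j) = \sum_{l \notin B} s_{jl} c_{p-1}^{B \cup \{l\}}(l)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{base}]
Abbreviate $f_p := f_p^{\{v\}}(v)$ and $c_p(v) := c_p^{\{v\}}(v)$. Thus $c_p(v)$ is the total weight of the simple cycles of length $p$ through $v$.

Let $X^\zeta$ be $X$ with row $v$ multiplied by $\zeta$, and let $\rho_* := \max_{|\zeta| \leq 1} \rho(X^\zeta)$. By (F2) and the Poisson integral, $\rho_*^2$ is at most three times the mean of $\rho(X^\zeta)^2$ over $|\zeta| = 2$. For such $\zeta$ the profile of $X^\zeta$ is at most $4S$, so (F2) gives $\E \rho_*^2 \leq 12 r^2$.

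For $|z| < 1/\rho_*$, the identity $\det(I+AB) = \det(I+BA)$ gives
$$ \det(I - zX^\zeta) = \det(I - zX^0) (1 - \zeta f(z)), \qquad f(z) := \sum_{p \geq 1} f_p z^p,$$
and $f$ is holomorphic in this disk. The left side is non-zero for all $|\zeta| \leq 1$, so $|f(z)| < 1$. Cauchy's estimate then gives $|f_p| \leq \rho_*^p$. By Lemma \ref{saw} and the concavity of the logarithm,
\begin{equation}\label{cycles}
c_p(v) \leq (24 r^2)^p \qquad \hbox{for all } v \hbox{ and } p.
\end{equation}

It remains to pass from simple cycles to all closed walks. Take any $t > 0$ with $96 r^2 t \leq 1$. For $v \in U \subset \{1,\ldots,n\}$, let $F_U(v)$ be the sum of $t^{|\gamma|} S_\gamma$ over the first-return walks at $v$ that stay in $U$. We show by induction on $|U|$ that $F_U(v) \leq 1/2$.

By loop erasure, such a walk consists of a simple cycle $(v,j_1,\ldots,j_{p-1},v)$ with a closed walk inserted at each $j_i$. This closed walk may be trivial, and stays in $U \setminus \{v,j_1,\ldots,j_{i-1}\}$. By the induction hypothesis, the possible insertions at $j_i$ have total weight at most $\sum_{k \geq 0} 2^{-k} = 2$. So \eqref{cycles} gives
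$$F_U(v) \leq \sum_{p \geq 1} 2^{p-1} (24 r^2 t)^p \leq \frac{1}{2}.$$
It follows that $\sum_{p \geq 0} t^p \tr S^p \leq 2n$. Since $\limsup_p (\tr S^p)^{1/p} = \rho(S)$ for a non-negative matrix, we get $t \rho(S) \leq 1$.
\end{proof}

\section{Planting an outlier}\label{plant-sec}

For $d \in [0,\infty)^n$, let $\mathcal{M}_d$ be the compact set of matrices $(\sqrt{s_{vl}}\, b_{vl})$ with $\sum_l |b_{vl}|^2 \leq d_v$ for every $v$.

\begin{proposition}\label{plant}
Suppose that each $d_v$ is either zero or at least one, and that $\rho_S(1+d) > 2\rho(S)$. Then there is a measurable function $M = M(X)$, with values in $\mathcal{M}_d$, such that
$$ \E \rho(X + X' + M) \geq \frac{1}{2} \rho_S(1+d)^{1/2},$$
where $X'$ is an independent copy of $X$.
\end{proposition}

In general $M$ must depend on $X$. In the star example of Remark \ref{examples}, the central row has to be shifted in the direction determined by the central column.

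By scaling we may assume that $\rho_S(1+d) = 1$, so that $\rho(S) < 1/2$. Let $R$ be the support of $d$, and let $J$ be its complement. The first step is to remove the cycles in $J$.

\begin{lemma}\label{acyclic}
By setting some entries of $S$ in the rows indexed by $J$ to zero, one can obtain a matrix $S'$ with $\rho_{S'}(1+d) \geq 1/2$ and with the following property. There is an enumeration $j_1,\ldots,j_m$ of $J$ such that row $j_k$ of $S'$ is supported in $R \cup \{j_1,\ldots,j_{k-1}\}$.
\end{lemma}

\begin{proof}
Let $y \geq 0$ be a Perron vector, so that $y = \diag(1+d) S y$. In block notation, $y_J = (I - S_{JJ})^{-1} S_{JR} y_R$. Define $\tilde y$ by
$$\tilde y_R := y_R, \qquad \tilde y_J := (I - 2S_{JJ})^{-1} 2S_{JR} y_R.$$
The Neumann series show that $\tilde y$ and $y$ have the same support. On this support put $\psi := \tilde y/y$. For $j \in J$ with $y_j > 0$ we have
$$ \sum_l s_{jl} y_l = y_j, \qquad \sum_l s_{jl} y_l \psi_l = \frac{1}{2} y_j \psi_j.$$
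By Markov's inequality, the terms with $\psi_l < \psi_j$ make up at least half of the first sum.

For $j \in J$, retain $s_{jl}$ only if $y_j, y_l > 0$ and $\psi_l < \psi_j$. Then $\diag(1+d) S' y \geq y/2$, and hence $\rho_{S'}(1+d) \geq 1/2$. Enumerate $J$ in non-decreasing order of $\psi$, placing the vertices with $y_j = 0$ anywhere.
\end{proof}

Let $Z$ be obtained from $X$ by keeping only the entries $X_{jl}$ with $j \in J$ and $s'_{jl} > 0$. Let $a$ be the random vector with $a_v = d_v$ for $v \in R$ and $a_j = \xi_j$ for $j \in J$, where $\xi$ is independent of $X$.

\begin{lemma}[Comparison]\label{couple}
For every $t > 0$,
$$ \P\Big( \max_{M \in \mathcal{M}_d} \rho(Z+M)^2 \geq t \Big) \geq \P( \rho_{S'}(a) \geq t ).$$
\end{lemma}

\begin{proof}
Fix $0 \leq k \leq m$ and a unit vector $u \in \C^R$. We define $y \in [0,\infty)^n$ as follows. First put $y_v := |u_v|^2$ for $v \in R$. Then, successively for $i = 1,\ldots,m$, put
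$$ \begin{cases} u_{j_i} := t^{-1/2} (Zu)_{j_i}, \quad y_{j_i} := |u_{j_i}|^2 & \hbox{if } i \leq k, \\ y_{j_i} := t^{-1} \xi_{j_i} (S'y)_{j_i} & \hbox{if } i > k. \end{cases}$$
By Lemma \ref{acyclic}, each step uses only coordinates that have already been defined. Say that $u$ is \emph{$k$-good} if
$$d_v (Sy)_v \geq t y_v \qquad \hbox{for all } v \in R.$$
Let $E_k$ be the event that some $u$ is $k$-good. It is measurable by compactness of the unit sphere.

Suppose that $u$ is $m$-good. Then its extension satisfies $(Zu)_j = \sqrt{t}\, u_j$ for $j \in J$. As $M$ ranges over $\mathcal{M}_d$, the numbers $(Mu)_v$ for $v \in R$ range independently over the disks of radius $(d_v (Sy)_v)^{1/2} \geq \sqrt{t}\, |u_v|$. So there is $M \in \mathcal{M}_d$ with $(Z+M)u = \sqrt{t}\, u$. Thus $E_m$ implies the event on the left side of the lemma.

Next suppose that $\rho_{S'}(a) \geq t$, and let $y' \geq 0$ be a Perron vector of $\diag(a) S'$. It does not vanish identically on $R$, because $S'_{JJ}$ is nilpotent. Normalise it so that $u := (\sqrt{y'_v})_{v \in R}$ is a unit vector. For $k=0$ the recursion gives $y \geq y'$, with equality on $R$, and so $u$ is $0$-good. Thus the event on the right side of the lemma implies $E_0$.

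It remains to show that $\P(E_k) \geq \P(E_{k-1})$. Condition on the rows $j_1,\ldots,j_{k-1}$ of $Z$ and on $\xi_{j_{k+1}},\ldots,\xi_{j_m}$. For each fixed $u$, the value of $y_{j_k}$ has the same conditional law in the two constructions, by (F3). The later coordinates of $y$ are given by the same non-decreasing functions of $y_{j_k}$. So the events that $u$ is $k$-good and that $u$ is $(k-1)$-good have the same conditional probability, say $\pi(u)$.

The event that $u$ is $(k-1)$-good has the form $\{\xi_{j_k} \geq \theta(u)\}$ with $\theta(u) \in [0,\infty]$. These events are nested as $u$ varies, so the conditional probability of $E_{k-1}$ equals $\sup_u \pi(u)$. The conditional probability of $E_k$ is at least $\pi(u)$ for every $u$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{plant}]
Choose a maximiser $M \in \mathcal{M}_d$ of $\rho(Z+M)$, measurably in $Z$. The matrix $X - Z + X'$ is complex Gaussian and independent of $Z$. Also $\exp \E \log a \geq (1+d)/2$ by (F3). Applying in turn (F2), Lemma \ref{couple}, (F1) and Lemma \ref{acyclic}, we obtain
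$$ \E \rho(X+X'+M) \geq \E \rho(Z+M) \geq \E \rho_{S'}(a)^{1/2} \geq \left( \tfrac{1}{2} \rho_{S'}(1+d) \right)^{1/2} \geq \tfrac{1}{2}. \qedhere$$
\end{proof}

\section{Ordering the rows}\label{order-sec}

The last ingredient is a general statement about functions of Gaussian vectors. Let $\mathcal{D}'_q$ be the set of $d \in \frac{1}{8}\mathcal{D}_q$ whose coordinates are each zero or at least one.

\begin{lemma}[Shifts of low-influence rows]\label{influence}
Let $g = (g_1,\ldots,g_n)$ consist of independent standard real Gaussian vectors. Let $\sigma$ be a random variable independent of $g$, and let $\phi(g,\sigma)$ be a real function with $\E \phi^2 \leq 1$. Then the indices can be ordered so that the following holds. If $q \geq 1$, $d \in \mathcal{D}'_q$, and $b = (b_1,\ldots,b_n)$ is a measurable function of $\sigma$ with $\|b_v\|^2 \leq 2d_v$ for all $v$, then
$$ \E \phi(g+b,\sigma) \leq e^q.$$
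\end{lemma}

\begin{proof}
Expand $\phi = \sum_\alpha \phi_\alpha(\sigma) H_\alpha(g)$ in the orthonormal Hermite basis, and let $\alpha_v$ be the part of the multi-index $\alpha$ belonging to $g_v$. Put
$$ I_v := \E \sum_{\alpha: \alpha_v \neq 0} 2^{-|\alpha|} \phi_\alpha^2.$$
Then $\sum_v I_v \leq \E \sum_\alpha |\alpha| 2^{-|\alpha|} \phi_\alpha^2 \leq 1$. Order the indices so that $I_v$ is non-increasing; then $I_v \leq 1/v$.

Let $v_1 < v_2 < \ldots$ be the support of $d$, and let $D_i := d_{v_1} + \ldots + d_{v_i}$. We have $i \leq D_i \leq (q + \log v_i)/8$, and so $I_{v_i} \leq e^{q - 8D_i}$. Let $b^{(i)}$ agree with $b$ at $v_1,\ldots,v_i$ and vanish elsewhere. Since $\E_g H_\alpha(g+b) = b^\alpha/\sqrt{\alpha!}$, we have
$$ \E \phi(g+b^{(i)},\sigma) - \E \phi(g+b^{(i-1)},\sigma) = \E \sum_{\alpha: \alpha_{v_i} \neq 0} \phi_\alpha \frac{(b^{(i)})^\alpha}{\sqrt{\alpha!}}.$$
Moreover
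$$\sum_\alpha 2^{|\alpha|} \frac{(b^{(i)})^{2\alpha}}{\alpha!} = \exp(2\|b^{(i)}\|^2) \leq e^{4D_i}.$$
By Cauchy--Schwarz, the difference above is at most $I_{v_i}^{1/2} e^{2D_i} \leq e^{q/2 - 2i}$ in magnitude. Summing over $i$ gives $\E \phi(g+b,\sigma) \leq 1 + e^{q/2}/(e^2-1) \leq e^q$.
\end{proof}

We can now prove Theorem \ref{main}.

\subsection{Upper bounds}

Choose an ordering that attains $\Lambda_q(S)$. For $s \geq 1$ we have $\mathcal{D}_{sq} \subset s\mathcal{D}_q$, and $\rho_S(1+Csd) \leq Cs\, \rho_S(1+d)$ by (F1). Theorem \ref{upper} with $K=\eps=1$ therefore gives
$$ \P( \rho(X)^2 > 2Cs \Lambda_q(S) ) \leq e^{-sq} \qquad (s \geq 1),$$
where $C$ is absolute. The same bound holds for $\rho_S(\xi)$. Since
$$1 + \int_1^\infty q s^{q-1} e^{-sq}\, ds \leq 1+q \leq 2^q,$$
the first two quantities in \eqref{equiv} are at most $4C \Lambda_q(S)$.

\subsection{Lower bounds}

Given $d \in \mathcal{D}_q$, form $d' \in \mathcal{D}'_q$ by dividing by $8$ and then replacing the coordinates less than one by zero. Then $1+d \leq 9(1+d')$. It is therefore enough to find an ordering for which $\rho_S(1+d)$ is suitably bounded for all $d \in \mathcal{D}'_q$.

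Suppose first that $X$ is complex Gaussian, and let $r^2 := (\E \rho(X)^{2q})^{1/q}$. This is positive by Proposition \ref{base}. Let $X'$ be an independent copy of $X$, with entries $\sqrt{s_{vl}}\, x'_{vl}$. We apply Lemma \ref{influence} with $\sigma := X$, with $g_v$ listing the real and imaginary parts of $(\sqrt{2}\, x'_{vl})_{l \leq n}$, and with
$$ \phi := \left( \frac{\rho(X+X')}{\sqrt{2}\, r} \right)^q.$$
As $X+X'$ has the law of $\sqrt{2} X$, we have $\E \phi^2 = 1$. Use the ordering supplied by the lemma, and let $d \in \mathcal{D}'_q$.

If $\rho_S(1+d) \leq 2\rho(S)$, then $\rho_S(1+d) \leq 192 r^2$ by Proposition \ref{base}. Otherwise, take $M(X)$ from Proposition \ref{plant}. Adding $M$ to $X'$ shifts each $g_v$ by a vector of squared length at most $2d_v$, which depends only on $X$. Hence
$$ \frac{1}{2} \rho_S(1+d)^{1/2} \leq \left( \E \rho(X+X'+M)^q \right)^{1/q} \leq \sqrt{2}\, e\, r.$$
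In both cases $\rho_S(1+d) \ll r^2$, and so $\Lambda_q(S) \ll r^2$.

Now let $X$ be real Gaussian, with an independent copy $X'$, and consider
$$ A(\zeta) := \frac{X+iX'}{2} + \zeta\, \frac{X-iX'}{2}.$$
The matrix $\sqrt{2} A(0)$ is complex Gaussian with profile $S$. On the unit circle,
$$A(e^{2i\alpha}) = e^{i\alpha} (X \cos \alpha + X' \sin \alpha),$$
whose spectral radius has the law of $\rho(X)$. By (F2), $\E \rho(X)^{2q} \geq \E \rho(A(0))^{2q}$. So the real case follows from the complex case.

For the Perron eigenvalue, let $r^2 := (\E \rho_S(\xi)^q)^{1/q}$, and write $\xi_v = |x_v|^2$ with independent $x_v$ of distribution $N(0,1)_\C$. Apply Lemma \ref{influence} to $\phi := (\rho_S(\xi)/r^2)^{q/2}$, with $g_v := \sqrt{2}\, x_v \in \R^2$. For $d \in \mathcal{D}'_q$, shift $x_v$ to $x_v + \sqrt{d_v}$. By (F3),
$$\exp \E \log |x_v+\sqrt{d_v}|^2 \geq \frac{1+d_v}{2}.$$
So (F1) and the lemma give $(\rho_S(1+d)/2)^{q/2} \leq e^q r^q$. Again $\Lambda_q(S) \ll r^2$, and \eqref{equiv} follows.

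\subsection{The lower tail}

The Carbery--Wright inequality \cite[Theorem 8]{cw} implies that a non-zero real polynomial $P$ of degree at most $k$ in Gaussian variables satisfies
$$ \P( |P|^{1/k} \leq \beta ) \ll \frac{\beta}{(\E |P|^{2/k})^{1/2}} \qquad (\beta > 0),$$
with an absolute constant. Apply this with $P = \|X^p\|_F^2$ and $k=2p$. Then $|P|^{1/k} \geq \rho(X)$, and $|P|^{1/k} \to \rho(X)$ as $p \to \infty$ by Gelfand's formula. Fatou's lemma gives
$$\P(\rho(X) < \beta) \ll \frac{\beta}{(\E \rho(X)^2)^{1/2}}.$$
Together with \eqref{equiv} for $q=1$, this proves the last assertion of Theorem \ref{main}.

\end{document}
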